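\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\rest}{\restriction}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\claim}[1]{\medskip\noindent\textit{Claim #1.}}

\title{Translating extenders into trees:\\ Sealing without a supercompact cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a procedure that translates a sufficiently strong extender into tree representations for the theory of a derived model. It needs neither fine structure nor an iterability hypothesis. We use it to remove the supercompact cardinal from Woodin's Sealing Theorem: if $\kappa$ is a Woodin limit of Woodin cardinals, then for some $\eta<\kappa$, Sealing holds in $V_\kappa[g]$ whenever $g\subseteq\Coll(\omega,\eta)$ is generic. Less is enough. If there are proper classes of Woodin cardinals and of strong cardinals, and some cardinal reflects the class of strong cardinals, then Sealing holds after a collapse.
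\end{abstract}

Let $\Gamma^\infty$ be the collection of universally Baire sets of reals. \textit{Sealing} says, roughly, that $L(\Gamma^\infty,\bR)$ is a model of determinacy whose theory cannot be changed by forcing. Woodin showed that if there is a proper class of Woodin cardinals and $\delta$ is supercompact, then Sealing holds after collapsing $2^\delta$. See \cite{Larson}, and see \cite{MS} for this form of the theorem and for a proof using derived models.

Sealing is much weaker than a supercompact cardinal in consistency strength. Sargsyan and Trang \cite{STexact} showed that it is consistent relative to a Woodin limit of Woodin cardinals, by forcing over a hybrid mouse. In \cite{STiter} they obtained it from a strong cardinal and a proper class of Woodin cardinals, provided that the universe is self-iterable. Neither result says whether large cardinals in this range, with no iterability assumed, make Sealing true in a generic extension of the given universe. We show that they do (see Question~\ref{question}). Unlike Woodin, we do not identify the cardinal that has to be collapsed.

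Our construction resembles the translation procedure of Sargsyan \cite{Sar}. There an extender is recovered from the uncollapse map between two hulls generated by a fixed family of terms, and a condensation lemma shows that smaller hulls give consistent answers. A pressing down argument on limits of Woodin cardinals then makes the local data global. We borrow this last step, but our construction goes in the opposite direction. We start with an extender, form the hulls generated by its embedding and a small set of generators, and prove that these hulls satisfy condensation for the whole theory of a derived model. The hulls then yield trees, and pressing down makes the trees available in a single generic extension.

\bigskip
\noindent\textbf{Sources.} The proof of Lemma~\ref{condensation} uses an infinite chain of counterexamples along which an ordinal parameter is eventually fixed. We took this idea from Sargsyan's construction of condensing sets for hod mice (see \cite{SarCov} and \cite[Chapter 9]{LSA}). Comparing the derived model of $V$ with that of an ultrapower is the method of \cite{STiter} and \cite{MS}. Lemma~\ref{iteration} is a simultaneous version of the genericity iteration in \cite{STF}. That a strong cardinal yields trees for $\Pi^2_1$ sets is due to Woodin (see \cite{DMT}), and Wilson \cite{Wilson} also obtains such trees by pressing down. The new point is that the two derived models need not be shown to be equal. One inclusion suffices, and that inclusion can be proved without iterability.

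\section{Translatable pairs}

We assume throughout that there is a proper class of Woodin cardinals. Reals are elements of $\omega^\omega$. We identify $\Coll(\omega,\nu)$ with $\nu^{<\omega}$, and a generic filter with its union. It is convenient to code sets of reals of generic extensions by ground model sets of sequences of ordinals.

\begin{definition}
Let $\eta$ be an infinite ordinal. A set $W\subseteq\eta^\omega$ is \emph{$\gamma$-uB} if there are trees $T,T'$ on $\eta\times Ord$ such that $W=p[T]$, and $p[T']=\eta^\omega\setminus p[T]$ in every extension by a poset of size $<\gamma$. It is \emph{uB} if it is $\gamma$-uB for all $\gamma$. In such an extension $W$ denotes $p[T]$, and for $w\in\eta^\omega$ we set
\[W^w=\{z\in\omega^\omega: w\circ z\in W\}.\]
\end{definition}

By the absoluteness of well-foundedness, the extension of $W$ does not depend on the choice of trees.

Let $\beta$ be a limit of Woodin cardinals, let $G\subseteq\Coll(\omega,{<}\beta)$ be generic, and let $\bR^*=\bigcup_{\alpha<\beta}\bR^{V[G\rest\alpha]}$. Let $\Hom^*$ consist of those $B\subseteq\bR^*$ such that $B$ and $\bR^*\setminus B$ are projections of trees lying in some $V[G\rest\alpha]$. These are exactly the extensions $A^*$ of the sets $A$ that are $\beta$-uB in some $V[G\rest\alpha]$. We use the following facts, for which see \cite{DMT}.
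\begin{enumerate}
\item (Woodin) The derived model $L(\Hom^*,\bR^*)$ satisfies $AD^+$, and its reals are $\bR^*$.
\item (Martin--Steel, Woodin) In an extension by a poset of size $<\beta$, every $\beta$-uB set of reals is $\gamma$-homogeneously Suslin for all $\gamma<\beta$.
\item If $h\in V(\bR^*)$ is generic for a poset of size $<\beta$, then $\bR^*$ and $\Hom^*$ also arise from a generic over $V[h]$. By homogeneity, $V[h]$ decides all statements about $V(\bR^*)$ with parameters in $V[h]$.
\end{enumerate}

\begin{definition}
A cardinal $\beta$ is \emph{closed} if it is a limit of Woodin cardinals, it has cofinality $\omega_1$, and for every $\eta<\beta$ there is $\gamma<\beta$ such that every $\gamma$-uB subset of $\eta^\omega$ is uB.
\end{definition}

The closed cardinals are the points of cofinality $\omega_1$ in a definable club class. If $\beta$ is closed, then ``uB'' and ``$\beta$-uB'' agree for subsets of $\eta^\omega$ with $\eta<\beta$. Inside a rank initial segment of $V$ we always use the second description.

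\begin{lemma}\label{coding}
Suppose $\beta$ is closed, $\eta<\beta$ is infinite, $h$ is generic for a poset of size $\leq\eta$, and $B$ is a $\beta$-uB set of reals in $V[h]$. Then there are a uB set $W\subseteq\eta^\omega$ in $V$, a sequence $w\in\eta^\omega\cap V[h]$, and a continuous function $r$ coded in $V[h]$, such that $B=r^{-1}(W^w)$. The equation persists to $\bR^*$, and $B$ is uB in $V[h]$.
\end{lemma}
\begin{proof}
Choose $\gamma<\beta$ with $\gamma>2^\eta$ such that all $\gamma$-uB subsets of $\eta^\omega$ are uB. In $V[h]$, let $(\mu_s:s\in\omega^{<\omega})$ be a $\gamma$-complete homogeneity system for $B$. Each $\mu_s$ is generated by a $\gamma$-complete measure of $V$. From a name for the system we get a sequence $(U_\xi:\xi<\eta)\in V$ of $\gamma$-complete measures that includes all of these. Let $W$ be the set of $v\in\eta^\omega$ such that $(U_{v(n)}:n<\omega)$ is a well-founded tower.

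There are fewer than $\gamma$ towers, so we can choose $X_\xi\in U_\xi$ such that no ill-founded tower has a thread through the sets $X_\xi$. The tree of attempts to build a tower and such a thread is $\gamma$-homogeneous and projects to $W$. Together with its Martin--Solovay tree, it witnesses that $W$ is $\gamma$-uB and that $W$ keeps its definition in $V[h]$. Hence $W$ is uB.

Let $w$ list the indices of the measures $\mu_s$, and let $r(z)(n)$ be the position in $w$ of the index of $\mu_{z\rest n}$. Then $B=r^{-1}(W^w)$ in $V[h]$. Both sides are $\beta$-uB there, so their extensions agree.
\end{proof}

We can now isolate the embeddings that will be translated into trees.

\begin{definition}[Translatable pair]\label{translatable}
A pair $(\beta,j)$ is \emph{translatable} if $\beta$ is closed and $j:V\to M$ is an extender ultrapower, with critical point $\delta<\beta$, such that
\begin{enumerate}
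\item $V_\beta\subseteq j(V_\delta)$,
\item $M$ is closed under $\omega$-sequences, and
\item for all $\eta<\beta$, every uB subset of $\eta^\omega$ is uB in $M$.
\end{enumerate}
\end{definition}

A \emph{point} is a triple $(W,w,x)$ such that, for some $\eta<\beta$, $W\in V$ is a uB subset of $\eta^\omega$, $w\in\eta^\omega\cap V(\bR^*)$ and $x\in\bR^*$. A \emph{property} $\Phi$ consists of a formula $\varphi$ and ordinals $c_0<\dots<c_k$. We say that $\Phi$ \emph{holds of} $(B,x)$ if
\[L_{c_k}(\Hom^*,\bR^*)\models\varphi(B,x,\Hom^*,c_0,\dots,c_{k-1}).\]

\begin{theorem}\label{main}
Suppose $(\beta,j)$ is translatable and $\Phi$ is a property. Then there is $\eta^*<\beta$ such that, whenever $g\subseteq\Coll(\omega,\eta^*)$ is generic, $V[g]$ has trees $T_W$ with the following feature. If $G\subseteq\Coll(\omega,{<}\beta)$ is generic, $g\in V(\bR^*)$ and $(W,w,x)$ is a point, then
\[(w,x)\in p[T_W]\iff\Phi\text{ holds of }(W^w,x).\]
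\end{theorem}

The proof occupies the remainder of this section. Fix $\beta$, $j:V\to M$, $\delta$ and $\Phi$. Fix also an inaccessible $\theta$ above $c_k$, $\beta$ and the extender, and let $H=V_\theta$. Then $j(H)=V_\theta^M$.

\subsection{Names and hulls}

A \emph{name} is a tuple $\tau=(\eta,W,\nu,t)\in V_\beta$ in which $W\subseteq\eta^\omega$ is uB, $\nu$ is an infinite cardinal, and $t:\nu^{<\omega}\to\eta^{<\omega}\times\omega^{<\omega}$ is monotone. We also require that for each $n$, densely many $q$ are such that both coordinates of $t(q)$ have length at least $n$. If $g\in\nu^\omega$ meets these dense sets, we let $(w,x)$ be the limit of the pairs $t(g\rest n)$, and we set
\[\tau[g]=(W^w,x).\]
Every point arises in this way from a name and a $V$-generic $g\in V(\bR^*)$. We call $(\tau,q)$ \emph{positive} if $q$ forces that $\Phi$ holds of $\tau[\dot g]$.

For $u\subseteq V_\beta$, possibly in a generic extension, let
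\[Z(u)=\{j(f)(a): a\in u^{<\omega},\ f\in V,\ f:V_\delta\to H\}.\]
Using Skolem functions in $V$, we see that $j[H]\cup u\subseteq Z(u)\prec j(H)$.

\begin{definition}
Let $\alpha<\beta$. A \emph{counterexample above $\alpha$} is a pair $(\tau,g)$, where $\tau=(\eta,W,\nu,t)$ is a name and $g\in\nu^\omega\cap V(\bR^*)$, such that
\begin{enumerate}
\item $g$ meets every dense subset of $\nu^{<\omega}$ that belongs to $Z(V_\alpha\cup\{\tau\}\cup\ran(g))$,
\item $(\tau,g\rest m)$ is positive for some $m$, and
\item $\Phi$ fails of $\tau[g]$.
\end{enumerate}
\end{definition}

Thus a counterexample is generic over a hull, and the hull is wrong about it. We will show that there are no counterexamples above a sufficiently large $\alpha<\beta$.

\subsection{Genericity iterations}

We need two theorems on iteration trees of length $\omega$, in the form in which they are used in \cite{STF}. A tree is \emph{$2^\omega$-closed} if the ultrapower of each model by the extender chosen from it is closed, in that model, under sequences of length $2^\omega$. Let $P$ be a countable transitive model of $ZFC$.
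\begin{enumerate}
\item (Neeman \cite{Neeman}) Suppose $\delta'$ is Woodin in $P$, $\gamma<\delta'$ and $y$ is a real. Then there is a $2^\omega$-closed tree of length $\omega$ on $P$, with critical points above $\gamma$, such that for every cofinal well-founded branch $d$, $y$ lies in a generic extension of the branch model by $\Coll(\omega,i_d(\delta'))$.
\item (Martin--Steel \cite{IT}) Suppose $\sigma:P\to V_\theta$ is elementary. Then every $2^\omega$-closed tree of length $\omega$ on $P$ has a cofinal branch $d$ for which there is an elementary embedding $\sigma'$ of the branch model into $V_\theta$ with $\sigma'\circ i_d=\sigma$.
\end{enumerate}

\begin{lemma}\label{iteration}
Let $(P_n,\pi_{n,m}:n\leq m\leq\omega)$ be a commuting system of elementary embeddings between countable transitive models of $ZFC$, all fixing $\omega_1^{P_0}$. Let $\sigma:P_\omega\to j(H)$ be elementary. Suppose that in $P_0$, $b$ is a limit of Woodin cardinals of cofinality $\omega_1$ and $\omega_1<\gamma<b$. Then in $V^{\Coll(\omega,\bR)}$ there are a commuting system $(P^*_n,\pi^*_{n,m}:n\le m\le\omega)$ of transitive models, and elementary maps $e_n:P_n\to P_n^*$ and $\sigma^*:P^*_\omega\to j(H)$, such that, with $b_n=e_n(\pi_{0,n}(b))$:
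\begin{enumerate}
\item $\pi^*_{n,m}\circ e_n=e_m\circ\pi_{n,m}$ and $\sigma^*\circ e_\omega=\sigma$;
\item the critical point of $e_n$ is above $\pi_{0,n}(\gamma)$;
\item for each $n<\omega$, $\bR^V$ is the set $\bR^*$ given by some $P_n^*$-generic subset of $\Coll(\omega,{<}b_n)$;
\item $\pi^*_{0,n}\rest\xi\in V$ for all $n<\omega$ and $\xi<b_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the generic extension, let $((n_s,y_s):s<\omega)$ enumerate $\omega\times\bR^V$. Let $\ell\in P_0$ map $\omega_1^{P_0}$ cofinally into $b$, and let $(\xi_s:s<\omega)$ enumerate $\omega_1^{P_0}$. We build systems $(P^s_n,\pi^s_{n,m},\sigma^s)\in V$, maps $P_n^s\to P_n^{s+1}$ commuting with them, and ordinals $\gamma_s\in P^s_0$ below the image of $b$. We begin with the given system and $\gamma_0=\gamma$.

At stage $s$, let $n=n_s$ and let $\delta'$ be a Woodin cardinal of $P_0^s$ between $\gamma_s$ and the image of $b$. Take Neeman's tree on $P^s_n$ for $y_s$ and $\pi^s_{0,n}(\delta')$, with critical points above $\pi^s_{0,n}(\gamma_s)$. Copy it to $P^s_m$ for all $m$ with $n\le m\le\omega$. Since $M$ is closed under $\omega$-sequences, we can apply the Martin--Steel theorem in $M$ to $\sigma^s$ and the copy on $P^s_\omega$. This gives a branch $d$ and a map $\sigma^{s+1}$.

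For $m\geq n$, let $P_m^{s+1}$ be the model along $d$ in the copy on $P^s_m$. It is well-founded, as it embeds into $j(H)$. For $m<n$, let $P_m^{s+1}=P_m^s$. The new maps $\pi^{s+1}_{m,m'}$ are the copy maps if $n\leq m$, the old maps if $m'<n$, and the old maps followed by the branch embedding if $m<n\le m'$. Finally choose $\gamma_{s+1}$ above the images in $P_0^{s+1}$ of $\delta'+\omega$ and $\ell(\xi_s)$.

Let the starred system be the direct limit. Clauses 1 and 2 are immediate. From stage $s$ on, the $n$th model is iterated only above $\pi^s_{0,n}(\gamma_s)$. Every map involved fixes $\omega_1^{P_0}$, so these ordinals are cofinal in $b_n$. This gives clause 4. It also shows that every rank initial segment of $P^*_n$ below $b_n$ is a countable set of $V$, and that every real of $V$ is generic over $P_n^*$ for a poset of size $<b_n$. Hence $b_n=\omega_1^V$, and clause 3 follows from the usual factoring argument for the Levy collapse (see \cite{STF}).
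\end{proof}

\subsection{Condensation}

\begin{lemma}\label{condensation}
There is $\alpha<\beta$ such that it is forced that there is no counterexample above $\alpha$.
\end{lemma}
\begin{proof}
Suppose not. By homogeneity, for each $\alpha<\beta$ there is a limit ordinal $\alpha'\in(\alpha,\beta)$ such that it is forced that some counterexample $(\tau,g)$ above $\alpha$ has $\tau\in V_{\alpha'}$ and $g\in V[G\rest\alpha']$. Iterating this in $V$, we get limit ordinals $\delta<\alpha_1<\alpha_2<\cdots$. As $\beta$ has uncountable cofinality, there is a cardinal $\gamma<\beta$ above all of them. Then $\Coll(\omega,\gamma)$ forces that there are pairs $(\tau_n,g_n)$, for $1\le n<\omega$, such that $(\tau_n,g_n)$ is a counterexample above $\alpha_n$ and $\tau_n\in V_{\alpha_{n+1}}$.

Let $\theta'>\theta$ be large. Let $\sigma:\bar V\to V_{\theta'}$ be elementary, with $\bar V$ countable and transitive, and with $H$, $j(H)$, $j\rest H$, $\beta$, $\gamma$, $\Phi$ and $(\alpha_n:n\geq1)$ in its range. Bars denote preimages under $\sigma$. Let $h\in V$ be $\bar V$-generic for $\Coll(\omega,\bar\gamma)$, and fix pairs $(\tau_n,g_n)\in\bar V[h]$ as above. In $\bar V[h]$ let
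\[Z_n=Z\big(\bar V_{\bar\alpha_n}\cup\{\tau_n\}\cup\ran(g_n)\big).\]
Then $Z_1\subseteq Z_2\subseteq\cdots$.

Let $P_0=\bar H$, let $P_\omega=\sigma^{-1}(j(H))$, and let $k_0=\sigma^{-1}(j\rest H)$. For $1\le n<\omega$, let $k_n:P_n\to P_\omega$ be the uncollapse map of $Z_n$. Put $\pi_{n,m}=k_m^{-1}\circ k_n$ and $\pi_{n,\omega}=k_n$. Apply Lemma~\ref{iteration} to this system, with $\sigma\rest P_\omega$, $\bar\beta$ and $\bar\gamma$.

For $n<\omega$, let $\Hom^*_n$ be the collection $\Hom^*$ computed over $P_n^*$ at $b_n$, with $\bR^V$ as its set of reals. Let $c^*_i=e_0(\bar c_i)$. For the rest of the proof, $\Phi$ is evaluated in $L_{c_k^*}(\Hom_0^*,\bR^V)$ with the parameters $c_i^*$. The map $e_0$ extends to $P_0[h]$ and fixes $\tau_n$ and $g_n$. So $\Phi$ fails of $\tau_n[g_n]$, and pairs of rank $<\bar\gamma$ that are positive in $P_0$ remain positive in $P_0^*$.

\claim{1} There is an ordinal $\rho\in P_0^*$ such that for every $n<\omega$, $\Hom^*_0$ is the collection of sets in $\Hom^*_n$ of Wadge rank $<\rho$.

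\medskip
Let $B\in\Hom_0^*$. By Lemma~\ref{coding}, $B$ is a continuous preimage of some $W^w$, where $w\in V$ and $W$ is $b_0$-uB in $P_0^*$, say via $(T,T')$. Let $\pi=\pi^*_{0,n}$. Then $\pi(W)$ is $b_n$-uB in $P_n^*$ via $(\pi(T),\pi(T'))$, and $\pi\circ w\in V$ by clause 4 of Lemma~\ref{iteration}. For each $z\in\bR^V$, one of $T$ and $T'$ has a branch over $w\circ z$. The map $\pi$ sends it to a branch of the corresponding tree over $\pi\circ w\circ z$. Therefore $W^w=\pi(W)^{\pi\circ w}$, and $B\in\Hom^*_n$.

So $\Hom_0^*\subseteq\Hom_n^*$. Now $\Hom_0^*$ is closed under complements and continuous preimages, and Wadge's lemma holds for $\Hom_n^*$. Hence $\Hom_0^*$ is a Wadge initial segment of $\Hom^*_n$. Its length $\rho$ does not depend on $n$. This proves Claim 1.

\claim{2} Let $1\leq n<\omega$. Suppose $\tau'\in P_n$, and $\tau=k_n(\tau')$ is a name of $\bar V$ of rank $<\bar\gamma$. Suppose $g'\in V$ is $P_n$-generic for the collapse occurring in $\tau'$. Then $\tau'[g']$, evaluated over $P_n^*$, equals $\tau[k_n\circ g']$, evaluated over $P_0^*$.

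\medskip
Let $W'\subseteq(\eta')^\omega$ and $W\subseteq\eta^\omega$ be the sets occurring in $\tau'$ and $\tau$. By clause 3 of Definition~\ref{translatable}, $W$ is $k_0(\bar\beta)$-uB in $P_\omega$. So $W'$ is $\pi_{0,n}(\bar\beta)$-uB in $P_n$, and hence $b_n$-uB in $P_n^*$. In particular, $\tau'[g']$ can be evaluated over $P_n^*$. The two real coordinates clearly agree. It remains to show that for $v\in(\eta')^\omega\cap V$,
\[v\in W'\text{ over }P_n^*\iff\sigma\circ k_n\circ v\in\sigma(W)\iff k_n\circ v\in W\text{ over }P_0^*.\]

For the first equivalence, the map $\sigma^*\circ\pi^*_{n,\omega}$ agrees with $\sigma\circ k_n$ on $\eta'\cup\{W'\}$. It sends the trees for $W'$ to trees of $M$ that project to $\sigma(W)$ and to its complement, and it sends branches to branches. As $\sigma\circ k_n\circ v\in M$, the equivalence follows.

For the second, the map $\sigma^*\circ\pi^*_{0,\omega}$ agrees with $\sigma\circ k_0=j\circ\sigma$ on $\eta\cup\{W\}$. The same argument shows that $k_n\circ v\in W$ over $P_0^*$ if and only if $j\circ\sigma\circ k_n\circ v\in j(\sigma(W))$. This sequence is $j(\sigma\circ k_n\circ v)$, so we are done by the elementarity of $j$. This proves Claim 2.

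\medskip
Call a pair $(\tau',q)\in P_n^*$ \emph{$n$-negative} if $q$ forces over $P_n^*$ the following statement about the symmetric collapse at $b_n$: if $\Gamma$ is the collection of sets in $\Hom^*$ of Wadge rank $<\rho$, then
\[L_{c_k^*}(\Gamma,\bR^*)\models\neg\varphi(\tau'[\dot g],\Gamma,c_0^*,\dots,c^*_{k-1}).\]
This notion is defined in $P_n^*$ from $b_n$ and the ordinals $\rho,c_0^*,\dots,c_k^*$, by a formula that does not depend on $n$. By Claims 1 and 2 and homogeneity, whenever $\tau'$, $\tau$ and $g'$ are as in Claim 2,
\begin{equation}\tag{$*$}
\Phi\text{ fails of }\tau[k_n\circ g']\iff(\tau',g'\rest m)\text{ is $n$-negative for some }m.
\end{equation}

If $\pi^*_{n,n+1}$ moves an ordinal $\xi\in P_0^*$, then $\pi^*_{n,\omega}(\xi)>\pi^*_{n+1,\omega}(\xi)$. If it does not, these two ordinals are equal. Since $P^*_\omega$ is well-founded, $\xi$ is moved for only finitely many $n$. So we can fix $n\geq1$ such that $\pi^*_{n,n+1}$ fixes all of $\rho,c_0^*,\dots,c_k^*$. This map sends $n$-negative pairs to $(n+1)$-negative pairs.

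The sequence $g_n$ has its entries in $Z_n$ and meets the dense sets in $Z_n$. So $k_n^{-1}\circ g_n$ is $P_n$-generic. Since $\Phi$ fails of $\tau_n[g_n]$, $(*)$ gives an initial segment $q$ of $g_n$ such that $k_n^{-1}(\tau_n,q)$ is $n$-negative. Lengthening $q$, we may assume also that $(\tau_n,q)$ is positive.

Now $Z_{n+1}$ includes $\bar V_{\bar\alpha_{n+1}}$, which contains $\tau_n$ and $q$. So $k_{n+1}$ is the identity on this set, and
\[\pi^*_{n,n+1}\big(k_n^{-1}(\tau_n,q)\big)=k_{n+1}^{-1}(\tau_n,q)=(\tau_n,q).\]
Here the first equality uses clauses 1 and 2 of Lemma~\ref{iteration}. Hence $(\tau_n,q)$ is $(n+1)$-negative.

Let $g'\in V$ extend $q$ and be $P_0$-generic for the collapse occurring in $\tau_n$. The models $P_0$ and $P_{n+1}$ agree below rank $\bar\alpha_{n+1}$. So $g'$ is also $P_{n+1}$-generic, and $k_{n+1}\circ g'=g'$. By $(*)$ for $n+1$, $\Phi$ fails of $\tau_n[g']$. But $(\tau_n,q)$ is positive and $g'$ is $P_0^*$-generic, so $\Phi$ holds of $\tau_n[g']$. This is a contradiction.
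\end{proof}

\subsection{The trees}

We now finish the proof of Theorem~\ref{main}. Let $\alpha$ be as in Lemma~\ref{condensation}, and let $\eta^*=2^\delta\cdot|V_\alpha|$. Then $\eta^*<\beta$.

For $f:V_\delta\to V_\delta$, $a\in V_\alpha^{<\omega}$ and $m<\omega$, let $E_{f,a,m}$ be the set of pairs $(\tau,q)$ with the following features:
\begin{enumerate}
\item $\tau=(\eta,W,\nu,t)$ is a name, and $q\in\nu^{<\omega}$ has length at least $m$;
\item if $j(f)\big(a^\frown\langle\tau\rangle^\frown(q\rest m)\big)$ is a dense subset of $\nu^{<\omega}$, then $q$ extends one of its elements.
\end{enumerate}
For each $\tau$, the set of $q$ with $(\tau,q)\in E_{f,a,m}$ is dense. There are at most $\eta^*$ of these sets, so in $V[g]$ we can list them as $(E_i:i<\omega)$.

In $V[g]$, let $T_W$ be the tree of attempts to build a pair $(w,x)$, a name $\tau=(\eta,W,\nu,t)$, and conditions $q_0\subsetneq q_1\subsetneq\cdots$ such that $(\tau,q_0)$ is positive and, for every $i$, $(\tau,q_{i+1})\in E_i$ and $t(q_i)$ extends $(w\rest i,x\rest i)$.

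Suppose $\Phi$ holds of $(W^w,x)$. The point $(W,w,x)$ arises from a name $\tau$ and a $V$-generic $g'$. Some initial segment of $g'$ is positive with $\tau$, and $g'$ meets every dense set of $V$. So $(w,x)\in p[T_W]$.

Conversely, suppose $(W,w,x)$ is a point and $(w,x)\in p[T_W]$. By absoluteness there is a branch in $V(\bR^*)$. Let $\tau$ and $g'=\bigcup_iq_i$ be given by it, so that $\tau[g']=(W^w,x)$. Every dense subset of $\nu^{<\omega}$ lies in $j(V_\delta)$. If it belongs to $Z(V_\alpha\cup\{\tau\}\cup\ran(g'))$, it therefore has the form $j(f)\big(a^\frown\langle\tau\rangle^\frown(g'\rest m)\big)$ for some $f$, $a$ and $m$ as above. Since $E_{f,a,m}$ is one of the $E_i$, the sequence $g'$ meets this dense set. As $(\tau,g')$ is not a counterexample above $\alpha$, $\Phi$ holds of $(W^w,x)$. This proves Theorem~\ref{main}.

\section{A question about Sealing}

For a set generic $h$, write $\Gamma^\infty_h$ and $\bR_h$ for $\Gamma^\infty$ and $\bR$ as computed in $V[h]$. Following Woodin (see \cite{MS}), \emph{Sealing} is the conjunction of these two statements.
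\begin{enumerate}
\item For every set generic $h$, $L(\Gamma^\infty_h,\bR_h)\models AD^+$, and the sets of reals of this model are exactly the members of $\Gamma_h^\infty$.
\item For all successive set generics $h$ and $h'$, there is an elementary embedding from $L(\Gamma^\infty_h,\bR_h)$ to $L(\Gamma^\infty_{h*h'},\bR_{h*h'})$ that sends each $A\in\Gamma^\infty_h$ to its canonical extension.
\end{enumerate}
The results recalled in the introduction leave the following question, which to our knowledge has not been answered before.

\begin{question}\label{question}
Does the conclusion of the Sealing Theorem follow from large cardinals in the range of a Woodin limit of Woodin cardinals, with no iterability hypothesis? In particular, if $\kappa$ is a Woodin limit of Woodin cardinals, must Sealing hold in a set generic extension of $V_\kappa$?
\end{question}

Both parts have a positive answer. Call $\delta$ \emph{uB-strong} if for every $\beta$ there is an extender ultrapower $j:V\to M$ with critical point $\delta$ such that $V_\beta\subseteq j(V_\delta)$ and, for all $\eta<\beta$, every uB subset of $\eta^\omega$ is uB in $M$.

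\begin{theorem}\label{sealing}
Suppose there are a proper class of Woodin cardinals and a uB-strong cardinal. Then there is $\eta^*$ such that Sealing holds in $V[g]$ whenever $g\subseteq\Coll(\omega,\eta^*)$ is generic.
\end{theorem}
\begin{proof}
Let $\delta$ be uB-strong.

\claim{1} For every closed $\beta>\delta$ there is $j$ such that $(\beta,j)$ is translatable.

\medskip
Let $j_0:V\to M_0$ witness that $\delta$ is uB-strong at $\beta$. Let $j:V\to M$ be the ultrapower by the extender derived from $j_0$ with generators in $V_\beta$. The factor map $M\to M_0$ is elementary and is the identity on $V_\beta$. This gives clauses 1 and 3 of Definition~\ref{translatable}. Clause 2 holds because $V_\beta$ is closed under $\omega$-sequences. This proves Claim 1.

\medskip
For closed $\beta>\delta$, let $c_0<c_1<\cdots$ be the first $\omega$ inaccessible cardinals above $\beta$. From now on, a property at $\beta$ means one whose ordinals are $c_0,\dots,c_k$ for some $k$. There are countably many of these, and $\beta$ has uncountable cofinality. So by Theorem~\ref{main}, there is a least $F(\beta)<\beta$ such that collapsing $F(\beta)$ produces the trees for all of them.

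\claim{2} There is $\eta^*$ such that $F(\beta)=\eta^*$ for a proper class of $\beta$.

\medskip
Otherwise $\xi\mapsto\sup F^{-1}\{\xi\}$ is a definable function on the ordinals. Take a closed $\beta>\delta$ that is closed under this function. Then $F(\beta)<\beta$ gives $\beta\leq\sup F^{-1}\{F(\beta)\}<\beta$, which is absurd. This proves Claim 2.

\medskip
Let $g\subseteq\Coll(\omega,\eta^*)$ be generic, and let $h$ and $h'$ be successive set generics over $V[g]$. Choose $\beta$ above the sizes of the posets involved, with $F(\beta)=\eta^*$. Passing to a further extension, choose a generic $G\subseteq\Coll(\omega,{<}\beta)$ such that $g,h,h'\in V(\bR^*)$. Let $D=L(\Hom^*,\bR^*)$.

There are measurable cardinals above $\beta$, so the sharp of $\Hom^*\cup\bR^*$ exists in $V[G]$. Let $I$ be the corresponding class of indiscernibles. It contains every $c_i$, and $L_{c_i}(\Hom^*,\bR^*)\prec D$. By Lemma~\ref{coding}, every element of $D$ is definable in $D$ from $\Hom^*$, finitely many members of $I$, and $(W^w,x)$ for some point $(W,w,x)$. By indiscernibility, any statement in $D$ about $(W^w,x)$, $\Hom^*$ and finitely many fixed members of $I$ is equivalent to a property of $(W^w,x)$.

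Two points $(W_0,w_0,x_0)$ and $(W_1,w_1,x_1)$, on $\eta_0$ and $\eta_1$, can be merged into one point $(W,w,x)$. Let $W\subseteq(\eta_0+\eta_1)^\omega$ be the union of $W_0$ and the shift of $W_1$ by $\eta_0$. Let $w$ interleave $w_0$ with the shift of $w_1$, and let $x$ interleave $x_0$ with $x_1$. Then $W_0^{w_0}$ and $W_1^{w_1}$ are fixed recursive preimages of $W^w$.

Let $V'$ be either $V[g*h]$ or $V[g*h*h']$. Let $\cH(V')$ be the class of elements of $D$ that are definable in $D$ from $\Hom^*$, members of $I$, and $(W^w,x)$ for some point with $w,x\in V'$.

\claim{3} $\cH(V')\prec D$. The reals in $\cH(V')$ are those of $V'$, and the sets of reals in $\cH(V')$ are the sets $A^*$ for $A\in(\Gamma^\infty)^{V'}$.

\medskip
We check the Tarski--Vaught criterion. Suppose $D$ satisfies an existential statement with parameters in $\cH(V')$. By merging, we may assume that the parameters come from a single point $(W_0,w_0,x_0)$ with $w_0,x_0\in V'$. Some witness is defined, by a formula $\chi$, from $\Hom^*$, a tuple $\vec\iota$ from $I$, and a second point. Merge the two points into $(W,w,x)$.

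The statement that $\chi$ defines a witness from $\Hom^*$, $\vec\iota$ and $(W^w,x)$ is a property of $(W^w,x)$. Let $T_W\in V[g]$ be its tree. Restrict $T_W$ to those pairs $(w,x)$ whose even parts are $w_0$ and $x_0$. The restricted tree lies in $V'$ and has a branch in $V[G]$, so it has a branch in $V'$. That branch gives a witness in $\cH(V')$.

Next let $B\in\cH(V')$ be a set of reals, defined from a point $(W,w,x)$ with $w,x\in V'$. Both ``$z\in B$'' and ``$z\notin B$'' are properties of $(W^w,x\oplus z)$. So $B$ and $\bR^*\setminus B$ are projections of trees in $V'$. Hence $B=A^*$ for some $A$ that is $\beta$-uB in $V'$, and $A\in(\Gamma^\infty)^{V'}$ by Lemma~\ref{coding}. In the same way, the values of any real in $\cH(V')$ are decided by trees in $V'$, so that real lies in $V'$. Conversely, every real of $V'$ is in $\cH(V')$, and so is $A^*$ for every $A\in(\Gamma^\infty)^{V'}$, again by Lemma~\ref{coding}. This proves Claim 3.

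\medskip
The transitive collapse of $\cH(V')$ sends $A^*$ to $A$, and it sends $\Hom^*$ to $(\Gamma^\infty)^{V'}$. As $\cH(V')$ is a proper class, its collapse is $L(\Gamma^\infty,\bR)^{V'}$. By Claim 3, this model satisfies $AD^+$ and has exactly $(\Gamma^\infty)^{V'}$ as its sets of reals. This is the first clause of Sealing.

Finally, $\cH(V[g*h])\subseteq\cH(V[g*h*h'])$, and both are elementary in $D$. The inclusion induces an elementary embedding between their collapses, which sends each universally Baire set to its canonical extension. Its definition uses $G$ only through $\bR^*$, so by homogeneity it is a class of $V[g*h*h']$. This is the second clause.
\end{proof}

Every supercompact cardinal is uB-strong. Indeed, if $j[\eta]\in M$ and $W\subseteq\eta^\omega$ is uB, then $W=\{v:j\circ v\in j(W)\}$ is uB in $M$. So Theorem~\ref{sealing} contains Woodin's theorem, apart from the size of the collapse.

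We end with two hypotheses far below a supercompact cardinal. Say that $\delta$ \emph{reflects the class of strong cardinals} if for every $\lambda$ there is an extender ultrapower $j:V\to M$ with critical point $\delta$ such that $V_\lambda\subseteq j(V_\delta)$, and $V$ and $M$ have the same strong cardinals below $\lambda$.

\begin{corollary}\
\begin{enumerate}
\item If $\kappa$ is a Woodin limit of Woodin cardinals, then there is $\eta<\kappa$ such that $V_\kappa[g]$ satisfies Sealing whenever $g\subseteq\Coll(\omega,\eta)$ is generic.
\item Suppose there are proper classes of Woodin cardinals and of strong cardinals, and some cardinal reflects the class of strong cardinals. Then Sealing holds in $V^{\Coll(\omega,\eta)}$ for some $\eta$.
\end{enumerate}
\end{corollary}
\begin{proof}
For clause 1, $V_\kappa$ is a model of $ZFC$ with a proper class of Woodin cardinals. Let $A$ be the set of pairs $(\eta,W)$ such that $V_\kappa\models$ ``$W$ is a uB subset of $\eta^\omega$''. As $\kappa$ is Woodin, some $\delta<\kappa$ is ${<}\kappa$-$A$-strong, as witnessed by extenders in $V_\kappa$. For the corresponding embeddings $j$, the set $j(A)$ consists of the pairs that are uB in $j(V_\kappa)$. So $\delta$ is uB-strong in $V_\kappa$, and we apply Theorem~\ref{sealing} there.

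For clause 2, let $\delta$ reflect the class of strong cardinals. Given $\beta$, choose a strong cardinal $\mu>\beta$, and choose $j:V\to M$ as in the definition for some $\lambda>\mu$. Then $\mu$ is strong in both $V$ and $M$, so $V_\mu$ is $\Sigma_2$-elementary in both. Being uB is a $\Pi_2$ property. Hence every uB set in $V_\beta$ is uB in $M$. So $\delta$ is uB-strong, and Theorem~\ref{sealing} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Larson} P.~B. Larson. \emph{The Stationary Tower}. University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem{IT} D.~A. Martin and J.~R. Steel. Iteration trees. \emph{J. Amer. Math. Soc.}, 7:1--73, 1994.

\bibitem{MS} S. M\"uller and G. Sargsyan. Towards a generic absoluteness theorem for Chang models. arXiv:2304.07623.

\bibitem{Neeman} I. Neeman. Optimal proofs of determinacy. \emph{Bull. Symbolic Logic}, 1:327--339, 1995.

\bibitem{SarCov} G. Sargsyan. Covering with universally Baire operators. \emph{Adv. Math.}, 268:603--665, 2015.

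\bibitem{Sar} G. Sargsyan. Translation procedures in descriptive inner model theory. arXiv, October 2021.

\bibitem{STexact} G. Sargsyan and N. Trang. The exact consistency strength of the generic absoluteness for the universally Baire sets. \emph{Forum Math. Sigma}, 12, 2024.

\bibitem{LSA} G. Sargsyan and N. Trang. \emph{The Largest Suslin Axiom}. arXiv:2112.04396.

\bibitem{STiter} G. Sargsyan and N. Trang. Sealing from iterability. \emph{Trans. Amer. Math. Soc. Ser. B}, 8:229--248, 2021.

\bibitem{STF} J.~R. Steel. A stationary-tower-free proof of the derived model theorem. In \emph{Advances in Logic}, Contemp. Math. 425. Amer. Math. Soc., 2007.

\bibitem{DMT} J.~R. Steel. The derived model theorem. In \emph{Logic Colloquium 2006}, Lect. Notes Log., pages 280--327. Assoc. Symbol. Logic, 2009.

\bibitem{Wilson} T.~M. Wilson. Universally Baire sets and generic absoluteness. \emph{J. Symbolic Logic}, 82:1229--1251, 2017.

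\end{thebibliography}

\end{document}
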